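\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathsf H}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\pr}{pr}

\title{Complete motivic decompositions in types $B$, $C$ and $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
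We determine the complete decomposition of the Chow motive mod $2$ of every projective homogeneous variety under a non-trialitarian group of type $B$, $C$ or $D$, in characteristic different from $2$. There is no restriction on the Tits algebras, the discriminant or the splitting pattern. To each Tits $2$-index reached by the group we attach a higher $J$-invariant, and we compute the multiplicities of the corresponding upper motive as the graded rank of an explicit operator built from it. The higher Tate traces of all upper motives follow, and in particular their Poincar\'e polynomials. For a quadratic form, the invariants amount to a graph on the splitting pattern. It tells exactly which upper motives occur in each orthogonal Grassmannian, and which Grassmannians have an indecomposable motive.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Karpenko \cite{K-inner,K-outer}, the motive mod $p$ of a projective homogeneous variety under a $p$-inner group is a sum of shifted upper motives. De Clercq and Qu\'eguiner-Mathieu \cite{dCQ} proved that such sums are classified by their higher Tate traces, that is, by their largest pure Tate summands over all field extensions. Two questions are left open by these results. Which upper motives occur in a given variety, and with which shifts? And what are the higher Tate traces of the upper motives themselves? We answer both for the groups of types $B$, $C$ and $D$ attached to algebras with involution. The prime is $p=2$, since at odd primes the motives in question are Artin--Tate.

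The model for such an answer is the theory of the maximal orthogonal Grassmannian, due to Vishik \cite{V-grass}; see \cite{PSZ} for the motivic statement.

\begin{thm}[Vishik, Petrov--Semenov--Zainoulline]
Let $X$ be the variety of maximal totally isotropic subspaces of a quadratic form of dimension $2a+1$, and let $e_1,\dots,e_a$ be its special Schubert classes mod $2$ over a splitting field. The motive of $X$ is a sum of shifts of one indecomposable motive, whose Poincar\'e polynomial is $\prod(1+t^i)$, the product being taken over those $i$ for which $e_i$ is not defined over the base field.
\end{thm}

This set of indices is encoded by the $J$-invariant, which was extended to all groups of inner type in \cite{PSZ}. It describes the motives of the generically split varieties. Most varieties are not generically split, quadrics to begin with, and their motives mix upper motives of several kinds. For these, one has Vishik's structure theory of motives of quadrics \cite{V-lens}, the method of shells \cite{GPS}, and results on generic varieties \cite{K-generic,NPSZ}. Two works are especially close to ours. Petrov and Semenov \cite{PS} view the $J$-invariant as a Hopf algebra which coacts on the Chow rings of all flag varieties over a splitting field. Lavrenov, Sechin and Zhykhovich \cite{LSZ} use quotients of Chow rings to define intermediate $J$-invariants of a quadratic form, which record the shifts of the upper motive of an orthogonal Grassmannian occurring in that same Grassmannian.

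We compute the multiplicity of every upper motive in every variety. The general statement is Theorem~\ref{main}. Here is what it says for a quadratic form $q$ of dimension $n\geq3$. Let $X_k$ be the variety of totally isotropic $k$-dimensional subspaces, and let $\mathcal P$ be the splitting pattern of $q$, that is, the set of its Witt indices over all extensions. For $a\in\mathcal P$, let $U_a$ be the upper motive of (a component of) $X_a$. We write $\FF=\mathbb Z/2\mathbb Z$.

\begin{thm}\label{intro}
The motive of $X_k$ is a sum of shifts of the $U_a$ with $a\in\mathcal P$ and $a\geq k$. For each $a\in\mathcal P$ there is a subset $I_a\subset\mathcal P\cap[0,a)$ which gives the multiplicities of $U_a$, for all $1\leq k\leq a$, in the following way.

Put $\delta_j=n-a-1-j$. Let $H$ be the commutative $\FF$-algebra with generators $\xi_j$, $j\in I_a$, and relations $\xi_j^2=\xi_{j-\delta_j}$, where $\xi_i=0$ for $i\notin I_a$. Let $\int\colon H\to\FF$ be the coefficient of $\prod_{j\in I_a}\xi_j$ in the basis of square-free monomials. Let $O=\Ch(\Gr(k,a))$, with tautological Chern classes $c_i$, and define $y_0,\dots,y_{k-1}\in H\otimes O$ by
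\[\sum_{j\in I_a}\xi_jx^j\equiv\sum_{i<k}y_ix^i\pmod{x^k+c_1x^{k-1}+\dots+c_k}.\]
Let $B$ be the free $O$-module with basis $z_S$, $S\subset\{0,\dots,k-1\}$, where $z_S$ has degree $\sum_{j\in S}\delta_j$. Let $\omega$ be its endomorphism
\[\omega(z_S)=\sum_{T\subset S}\Bigl(\int\prod_{i\in T}y_i\Bigr)z_{S\setminus T}.\]
Then the number of summands $U_a\{i\}$ in the complete decomposition of $M(X_k)$ is the dimension of the degree $i$ part of $\omega(B)$.
\end{thm}

The proof treats a Tate trace as a ring, namely the Chow ring mod $2$ modulo numerical equivalence, in the spirit of Vishik's isotropic motives \cite{V-iso}. In \S\ref{mult.sec} we carry the Hopf-theoretic idea of \cite{PS} over from a splitting field to the partial splitting fields. In \S\ref{ring.sec} we compute the numerical rings of all flag varieties, using analogues over a division algebra of Vishik's elementary classes \cite{V-u}. In \S\ref{main.sec} we find the Hopf algebras and their coactions.

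The main consequences are the following.
\begin{enumerate}
\item The higher Tate traces and Poincar\'e polynomials of all upper motives in types $B$, $C$, $D$ are given by a finite triangular recursion (Corollary~\ref{traces}).
\item For a quadratic form, the sets $I_a$ are a complete invariant of the shape of the motivic decompositions (Corollary~\ref{complete}).
\item A shift of $U_a$ is a summand of $M(X_k)$ if and only if $|I_a|\leq k\leq a$. This decides when $M(X_k)$ is indecomposable (Corollary~\ref{occurs}).
\end{enumerate}
We do not determine which systems of higher $J$-invariants actually occur. That problem contains the determination of all splitting patterns of quadratic forms.

\subsection{Notation}
The base field $F$ has characteristic different from $2$. Varieties are smooth and projective, but need not be connected. Chow groups $\Ch$ and motives have coefficients in $\FF$, and $M\{i\}$ is a Tate shift of $M$. We refer to \cite{EKM} for these notions and for the total Steenrod operation $\Sq$. A variety is \emph{isotropic} if it has a closed point of odd degree, and \emph{anisotropic} otherwise. Two connected varieties are \emph{equivalent} if each is isotropic over the function field of the other. A field is \emph{$2$-special} if the degrees of its finite extensions are powers of $2$. Given elements $z_j$ of a ring, we put $z_S=\prod_{j\in S}z_j$.

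\section{Preliminary results}

Let $A$ be a central simple $F$-algebra of degree $n\geq3$ with an orthogonal or symplectic involution $\sigma$. Write $A=\End_D(V)$ with $D$ a division algebra. Then $\deg D$ is a power of $2$, and $\sigma$ is adjoint to a hermitian or skew-hermitian form on $V$. For $0<k_1<\dots<k_r\leq n/2$, let $X(k_1,\dots,k_r)$ be the variety of flags of totally isotropic submodules of $V$ of reduced dimensions $k_i$. Similarly, let $S(k_1,\dots,k_r)$ be the variety of flags of submodules of $D$. We abbreviate $X_k=X(k)$ and $S_k=S(k)$, and put $X_0=\Spec F$.

Up to isogeny, every absolutely simple group of type $B$, $C$ or $D$ which is not trialitarian comes from such a pair $(A,\sigma)$. Its projective homogeneous varieties are connected components of the $X(k_1,\dots,k_r)$; see \cite[\S26]{KMRT} and \cite{MPW}. Call a variety \emph{admissible} if it is a finite product whose factors are unions of components of varieties $X(k_1,\dots,k_r)$ or $S(k_1,\dots,k_r)$.

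We use the following results of \cite{CM,K-inner,K-outer}. The motive of an admissible variety has a unique complete decomposition, and its indecomposable summands have local endomorphism rings. Each of them is a shift of the upper motive $U_Z$ of a connected variety $Z$ which is projective homogeneous over $F$ or over a quadratic extension of $F$. Two such upper motives are isomorphic if and only if the varieties are equivalent. Finally, $(U_Z)_E$ has a Tate summand if and only if $Z_E$ is isotropic.

\begin{defi}
Let $E/F$ be an extension with $E$ a $2$-special field. Let $m$ be the index of $A_E$, let $a$ be the largest integer with $X_a(E)\neq\emptyset$, and let $X$ be a connected component of $X_a\times S_m$ with an $E$-point. We call $\lambda=(a,m,X)$ a \emph{level} of $(A,\sigma)$, and we put $U_\lambda=U_X$ and $K_\lambda=F(X)$. Levels with equivalent varieties are identified.

If $\sigma$ is symplectic and $m=1$, then $a=n/2$, and we replace $X$ by the equivalent variety $S_1$. This is the \emph{split symplectic} level.
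\end{defi}

Levels correspond to the Tits $2$-indexes of the group over the extensions of $F$. Fix a level, write $K=K_\lambda$ and $b=a/m$, and let $x_0\in X(K)$ be the generic point. Let $E'$ be the function field of a component of $X_E$ with a rational point. It contains $K$ and is purely transcendental over $E$. So over each of the three fields $E$, $E'$ and $K$, Morita equivalence turns $V$ into a space over a division algebra $\Delta$ of degree $m$, of the form
\begin{equation}\label{witt}
V=W\oplus V_0\oplus W'.
\end{equation}
Here $W$ and $W'$ are totally isotropic $\Delta$-spaces of dimension $b$, in duality, and their orthogonal complement $V_0$ has no non-zero isotropic vector over any extension of odd degree. Over $K$ we take for $W$ the subspace given by $x_0$ (any Lagrangian at the split symplectic level).

For a $\Delta$-space $V'$, let $\Fl(k_1,\dots,k_r;V')$ be the variety of all flags of submodules of reduced dimensions $k_i$. The varieties $S(k_1,\dots,k_r)$ become of this form, with $\dim_\Delta V'=(\deg D)/m$. Choose a basis of $V'$, and dual bases of $W$ and $W'$. A \emph{coordinate flag} is a flag whose terms are spanned by basis vectors.

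\begin{lem}\label{count}
Over any of these three fields, the motive of $X(k_1,\dots,k_r)$ or $\Fl(k_1,\dots,k_r;V')$ is a sum of Tate motives, one for each coordinate flag in the variety, and of shifts of motives of anisotropic varieties.
\end{lem}

\begin{proof}
Let $\mathbb G_m$ act on the $i$-th basis vector of $W$ or $V'$ with weight $i$, on that of $W'$ with weight $-i$, and trivially on $V_0$. By \cite[\S3]{Bros}, the motive is a sum of shifts of the motives of the components of the fixed locus. The fixed flags are the graded ones, and the coordinate flags are isolated among them. Over an extension of odd degree, $\Delta$ is still a division algebra and $V_0$ has no isotropic vector, so every fixed flag is a coordinate flag. The other components are therefore anisotropic.
\end{proof}

\begin{prop}\label{summands}
Every indecomposable summand of the motive of an admissible variety $Y$ is a shift of $U_\lambda$ for a unique level $\lambda$.
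\end{prop}

\begin{proof}
Let $U_Z\{i\}$ be the summand. Let $E$ be a $2$-special closure of $F(Z)$, with level $\lambda=(a,m,X)$. Then $X$ is isotropic over $F(Z)$. Enlarging $Y$, we may assume that no component of its factors is omitted. By Lemma~\ref{count}, the Tate trace of $M(Y)$ has the same rank over $E$, $E'$ and $K$. The Tate trace of a summand can only grow under field extension, so the same holds for $U_Z$. Hence $Z_K$ is isotropic, and $Z$ is equivalent to $X$.
\end{proof}

For a variety $Y$ over $F$ or $K$, let $N(Y)=N_\lambda(Y)$ be the quotient of $\Ch(Y_K)$ by the radical of the pairing $(u,v)\mapsto\deg(uv)\in\FF$. It is a ring, graded by codimension, with a perfect pairing. It inherits pull-backs and push-forwards. The dimension of $N^i(Y)$ is the multiplicity of $\FF\{i\}$ in the Tate trace of $M(Y_K)$. We have $N(Y)=0$ if $Y_K$ is anisotropic, and a product with an anisotropic factor is anisotropic. Lemma~\ref{count} therefore gives the K\"unneth formula
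\[N(Y\times Y')=N(Y)\otimes N(Y')\]
for admissible varieties.

\begin{lem}\label{LH}
Let $f\colon P\to Z$ be a smooth morphism of $K$-varieties and let $u_i\in N(P)$. Assume that every isotropic component of $Z$ has a rational point over which the $u_i$ restrict to a basis of the numerical ring of the fiber. Then the $u_i$ are linearly independent over $N(Z)$.
\end{lem}

\begin{proof}
The matrix $(f_*(u_iu_j))$ is invertible modulo the nilpotent ideal $N^{>0}(Z)$, hence invertible.
\end{proof}

\section{Multiplicities of upper motives}\label{mult.sec}

We keep the level $\lambda=(a,m,X)$ fixed, and $Y$ denotes an admissible variety. Let $R(Y)$ be the image of $\Ch(Y)$ in $N(Y)$. Its elements are called \emph{rational}. Put $R=R(X)$. Since $X$ is connected, $R=\FF\oplus R^+$, where $R^+$ is the part of positive degree.

\begin{lem}\label{norm}
The number of summands $U_\lambda\{i\}$ in the complete decomposition of $M(Y)$ is the dimension of the degree $i$ part of $\pr_{Y*}R(X\times Y)\subset N(Y)$.
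\end{lem}

\begin{proof}
The multiplicity of correspondences is a surjective homomorphism from the local ring $\End(U_\lambda)$ to $\FF$, so its kernel is the maximal ideal. The number in question is thus the rank of the pairing $(\alpha,\beta)\mapsto\mult(\beta\circ\alpha)$ between morphisms $\alpha\colon U_\lambda\{i\}\to M(Y)$ and $\beta\colon M(Y)\to U_\lambda\{i\}$. The projector defining $U_\lambda$ has multiplicity $1$, so the rank does not change if we replace $U_\lambda$ by $M(X)$. We then have
\[\mult(\beta\circ\alpha)=\deg\bigl(\alpha(x_0)\cdot(\pr_{Y*}\beta)_K\bigr),\]
where $\alpha(x_0)$ is the restriction of $\alpha$ to the generic fiber $Y_K$. By localization, $\alpha(x_0)$ runs through all of $\Ch_i(Y_K)$. The claim follows.
\end{proof}

Put
\[H=N(X)/R^+N(X),\qquad\HH=\Spec H.\]
Restriction to $x_0$ defines a point $e\in\HH(\FF)$. By localization again, each $u\in N(Y)$ has a \emph{rational lift}, that is, an element $\tilde u\in R(X\times Y)\subset N(X)\otimes N(Y)$ with $\tilde u(x_0)=u$.

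\begin{prop}\label{group}
The image $\rho(u)$ of $\tilde u$ in $H\otimes N(Y)$ depends only on $u$. The map $\rho$ is a homomorphism of graded rings, compatible with pull-backs along $F$-morphisms, and $\rho(u)=1\otimes u$ if $u$ is rational. The scheme $\HH$ is a group scheme with unit $e$, and $\rho$ defines an action of $\HH$ on $N(Y)$. For $Y=X$, the map $H\to H\otimes H$ induced by $\rho$ is dual to $(g,g')\mapsto g^{-1}g'$.
\end{prop}

\begin{proof}
Choose rational lifts $\tilde u_i$ of a homogeneous basis of $N(Y)$. The matrix $(\pr_{X*}(\tilde u_i\tilde u_j))$ has entries in $R$ and is invertible modulo $R^+$, so it is invertible over $R$. The $\tilde u_i$ are therefore linearly independent over $N(X)$, and form a basis of $N(X)\otimes N(Y)$ by a dimension count. Pairing a rational class with the $\tilde u_j$ shows that its coordinates in this basis lie in $R$. Thus
\[R(X\times Y)=\bigoplus_iR\,\tilde u_i.\]
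Two rational lifts of $u$ consequently differ by an element of $\sum R^+\tilde u_i$, and $\rho$ is well defined. Products and pull-backs of rational lifts are rational lifts, and $1\otimes u$ is one if $u$ is rational. This gives the second assertion.

Let $\Lambda$ be a commutative $\FF$-algebra and $g\in\HH(\Lambda)$. Evaluating $\rho$ at $g$ gives an endomorphism $\rho_g$ of $\Lambda\otimes N(Y)$, which is an automorphism because the $\tilde u_i$ form a basis. For $Y=X$ it fixes $R$, so it induces an automorphism $\varphi_g$ of $\HH_\Lambda$. We claim that
\begin{equation}\label{laws}
\varphi_g(g)=e\qquad\text{and}\qquad\rho_g\circ\rho_{\varphi_g(g')}=\rho_{g'}\quad\text{for all $Y$ and all }g'\in\HH(\Lambda).
\end{equation}
For the first identity, let $u\in N(X)$. The restriction of $\tilde u$ to the diagonal is rational, so it takes the same value at $g$ and at $e$. These values are $u(\varphi_g(g))$ and $u(e)$. For the second, let $u\in N(Y)$. The rational class $\tilde u$ is fixed by $\rho_g\otimes\rho_g$. Evaluating this equality at $g'$ in the first factor gives $\rho_g(\rho_{\varphi_g(g')}(u))=\rho_{g'}(u)$.

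By the first identity, $g$ is determined by the automorphism $\rho_g$ of $\Lambda\otimes N(X)$. By the second, these automorphisms form a group. This defines a group law on $\HH$ with $g^{-1}g'=\varphi_g(g')$, and \eqref{laws} says that $\HH$ acts on every $N(Y)$.
\end{proof}

The finite-dimensional Hopf algebra $H$ has a unique non-zero left invariant linear form $\int\colon H\to\FF$, and the pairing $(u,v)\mapsto\int uv$ is perfect \cite[Ch.~V]{Sw}. Define
\[\omega=\omega_\lambda=\bigl({\textstyle\int}\otimes1\bigr)\circ\rho\colon\ N(Y)\longrightarrow N(Y).\]

\begin{prop}\label{omega}
The form $\int$ is homogeneous, and $\pr_{Y*}R(X\times Y)=\omega(N(Y))$.
\end{prop}

\begin{proof}
Let $\theta\in R$ be a non-zero homogeneous element of maximal degree. Since $\theta R^+=0$, the non-zero homogeneous form $u\mapsto\deg(\theta u)$ on $N(X)$ factors through a form $\phi$ on $H$. For every $Y$ and every rational lift we have
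\begin{equation}\label{push}
\pr_{Y*}\bigl((\theta\otimes1)\tilde u\bigr)=(\phi\otimes1)\rho(u).
\end{equation}
Take $Y=X$. The left-hand side is rational, so its image in $H$ is a constant. Thus $\phi\bigl(g\mapsto u(g^{-1}g')\bigr)$ is independent of $g'$ for all $u\in H$. This means that $\phi$ is left invariant, so $\phi=\int$. By \eqref{push}, the image of $\omega$ is contained in $\pr_{Y*}R(X\times Y)$.

For the converse, choose a homogeneous $v\in N(X)$ with $\phi\bigl(g\mapsto v(g^{-1})\bigr)=1$. Then $\omega(v)$ is a homogeneous element of $R$ with non-zero image in $H$, so $\omega(v)=1$. Given $w\in R(X\times Y)$, work on $X\times X\times Y$ and put
\[w'=\pr_{13*}(\pr_{12}^*\tilde v\cdot\pr_{23}^*w)\in R(X\times Y).\]
Pushing forward along the first factor before the second, we find
\[\pr_{Y*}\bigl((\theta\otimes1)w'\bigr)=\pr_{Y*}\bigl((\omega(v)\otimes1)w\bigr)=\pr_{Y*}w.\]
By \eqref{push}, the left-hand side is $\omega(w'(x_0))$.
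\end{proof}

\section{Tate traces of flag varieties as rings}\label{ring.sec}

In this section all varieties are over $K$. By Lemma~\ref{count}, the numerical ring of a flag variety vanishes unless $m$ divides all the $k_i$. For $X(k_1,\dots,k_r)$ it also vanishes if $k_r>a$. We exclude these cases, and write $k_i=\ell_im$ and $\ell=\ell_r$.

Let $O(\ell_1,\dots,\ell_r;c)$ be the universal commutative $\FF$-algebra carrying monic polynomials $p_i(x)$ of degrees $\ell_i$ such that
\[p_1\mid p_2\mid\dots\mid p_r\mid x^c.\]
We grade it so that $x$ has degree $m^2$ and the $p_i$ are homogeneous. Up to rescaling of the degrees, it is the Chow ring mod $2$ of an ordinary flag variety of a $c$-dimensional space. In particular, its dimension is the number of coordinate flags of that variety, and refining the flags gives injective ring homomorphisms.

Write $\PP(V')=\Fl(m;V')$, and let $L$ be its tautological bundle of $\Delta$-modules. Let $h$ be the top Chern class of the vector bundle $\Hom_\Delta(L,\Delta)$, which has rank $m^2$. Linear forms on $V'$ give sections of this bundle, so $h^i=[\PP(C)]$ for any subspace $C\subset V'$ of codimension $i$. With Lemma~\ref{count}, this gives
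\[N(\PP(V'))=\FF[h]/(h^c),\qquad c=\dim_\Delta V'.\]

Let $Z$ be $\Fl(\ell m;V')$ or $X_{\ell m}$, with tautological bundle $\mathcal E$. Let $f\colon\PP(\mathcal E)\to Z$ be the bundle of submodules $L\subset\mathcal E$ of reduced dimension $m$. Let $g$ be the map from $\PP(\mathcal E)$ to $\PP(V')$, respectively $X_m$, which remembers only $L$. We write $h$ for all pull-backs of $h$. The flag variety $\PP(\mathcal E)$ has $\ell$ times as many coordinate flags as $Z$. By Lemmas~\ref{count} and~\ref{LH}, there is therefore a unique monic polynomial $p$ of degree $\ell$ with
\begin{equation}\label{pb}
N(\PP(\mathcal E))=N(Z)[h]/(p(h)).
\end{equation}
The map $f_*$ takes the coefficient of $h^{\ell-1}$ in the basis $1,\dots,h^{\ell-1}$. In particular, the coefficient $c_1(p)$ of $x^{\ell-1}$ in $p$ equals $f_*(h^\ell)$. On a flag variety we obtain by pull-back one polynomial $p_i$ for each term $\mathcal E_i$ of the flag. Since $\PP(\mathcal E_i)\subset\PP(\mathcal E_{i+1})$, Lemma~\ref{LH} shows that $p_i$ divides $p_{i+1}$.

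\begin{lem}\label{typeA}
The polynomials $p_i$ define an isomorphism
\[O(\ell_1,\dots,\ell_r;c)\simeq N(\Fl(k_1,\dots,k_r;V')),\qquad c=\dim_\Delta V'.\]
\end{lem}

\begin{proof}
Since $h^c=0$, the polynomial $p_r$ divides $x^c$, and we get a homomorphism between rings of the same dimension.

Consider first $Z_\ell=\Fl(m,2m,\dots,\ell m;V')$. The fiber of $Z_\ell\to Z_{\ell-1}$ over a coordinate flag with last term $E_0$ is $\PP(V'/E_0)$. We claim that $c_1(p_\ell)=f_*(h^\ell)$ restricts to $h$ on this fiber. Write $h^\ell=[\PP(C)]$ with $C\cap E_0=0$. Over the fiber, the scheme $g^{-1}\PP(C)$ consists of the pairs $L\subset E_0\oplus L$ with $L\subset C$. It has the expected codimension and maps isomorphically onto the hyperplane $\PP((C\oplus E_0)/E_0)$. This proves the claim. By Lemmas~\ref{count} and~\ref{LH}, the ring $N(Z_\ell)$ is generated over $N(Z_{\ell-1})$ by $c_1(p_\ell)$. So the homomorphism is surjective, hence bijective, for $Z_\ell$.

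For any other flag variety it is injective, as one sees by pulling back to $Z_\ell$, and hence bijective.
\end{proof}

We turn to isotropic flags, and assume until Remark~\ref{special} that the level is not the split symplectic one. Put $Q=X_m$. Let $\varepsilon$ and $\varepsilon'$ be the classes of $\PP(W)$ and $\PP(W')$ in $Q$. They have codimension $\delta_0$, where
\begin{equation}\label{delta}
\delta_j=m(n-a-m)+\frac{m(m\mp1)}2-jm^2,
\end{equation}
with the upper sign if $\sigma$ is orthogonal and the lower sign if it is symplectic. Note that $m$ does not divide $\delta_j$ if $m\geq2$. By \eqref{pb}, there is a unique polynomial
\[z(x)=z_0+z_1x+\dots+z_{\ell-1}x^{\ell-1}\in N(X_{\ell m})[x]\quad\text{with}\quad g^*\varepsilon'=z(h).\]
The class $z_j$ has degree $\delta_j$. On $X(k_1,\dots,k_r)$ we use the polynomial $z$ pulled back from $X_{k_r}$. Put $w_i=f_*(h^ig^*\varepsilon')$. The classes $w_0,\dots,w_{\ell-1}$ are obtained from $z_{\ell-1},\dots,z_0$ by a unitriangular matrix whose entries are polynomials in the coefficients of $p$.

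\begin{prop}\label{ring}
Put $O=O(\ell_1,\dots,\ell_r;b)$. The ring $N(X(k_1,\dots,k_r))$ is an $O$-algebra, free as a module with basis $z_S$, $S\subset\{0,\dots,\ell-1\}$. Its multiplication is determined by the following rules.
\begin{enumerate}
\item If $m\geq2$, then $z_j^2=0$.
\item If $m=1$, then $w_i^2$ is the component of degree $2\deg w_i$ of
\[f_*\bigl(h^i(1+h)^{n-a+i}\,p_r(1+h)^{-1}z(h)\bigr).\]
For $X_a$ this reads $z_j^2=z_{j-\delta_j}$, where $z_i=0$ for $i<0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The variety $Q$.} All powers of $h$ have degree $0\in\FF$ on $Q$. Indeed, $Q$ is a quadric if $m=1$, and $\dim Q=\delta_0+(b-1)m^2$ is not a multiple of $m^2$ if $m\geq2$. Moreover $\deg(\varepsilon'h^{b-1})=1$ and $\varepsilon'h^b=0$. So the $2b$ classes $h^i$ and $\varepsilon'h^i$ with $i<b$ have an invertible intersection matrix. They form a basis of $N(Q)$ by Lemma~\ref{count}, and the same holds with $\varepsilon$ in place of $\varepsilon'$. The class $h^b$ is orthogonal to this basis, so it vanishes. By \eqref{pb}, $p_r$ divides $x^b$, which gives the $O$-algebra structure.

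\emph{Squares.} Let $T_f$ be the relative tangent bundle of $f$, and let $\nu$ be the normal bundle of $\iota\colon\PP(W')\to Q$. In the Chow ring of $X_{\ell m}$ we have, by \cite[\S61]{EKM},
\[\Sq(w_i)=f_*\bigl(\Sq(h)^i\,c(T_f)^{-1}\,g^*\iota_*c(\nu)\bigr).\]
The classes $\Sq(h)$ and $c(T_f)$ are pulled back from the variety of all pairs $L\subset\mathcal E$ in $V$. By Lemma~\ref{typeA}, they are numerically polynomials in $h$ and the coefficients of $p$. Likewise, $c(\nu)$ is numerically a polynomial in $h$. Hence the image of $\Sq(w_i)$ in $N(X_{\ell m})$ lies in $\sum_jOz_j$. Its component of degree $2\deg w_i$ is $w_i^2$. It follows that every $z_j^2$ lies in $\sum_iOz_i$.

If $m\geq2$, this module has no non-zero element of degree divisible by $m$, whereas $m$ divides $2\delta_j$. This gives (1). If $m=1$, then $\Sq(h)=h(1+h)$, $c(T_f)=p(1+h)$ and $c(\nu)=(1+h)^{n-a}$, which gives the formula in (2). On $X_a$ we have $p=x^a$, and $w_i=z_{a-1-i}$ has degree $d=n-2a+i$. The formula becomes $f_*(h^i(1+h)^dz(h))$, so $w_i^2=w_{i+d}$, as stated.

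\emph{The basis.} Put $Y_\ell=X(m,2m,\dots,\ell m)$. The variety $Y_{\ell-1}$ is connected. The fiber of $Y_\ell\to Y_{\ell-1}$ over a coordinate flag with last term $E_0\subset W$ is the variety $Q'$ of isotropic lines of
\[E_0^\perp/E_0=(W/E_0)\oplus V_0\oplus W'',\qquad W''=W'\cap E_0^\perp.\]
By the proof of Lemma~\ref{typeA}, the class $c_1(p_\ell)$ restricts to $h$ on $Q'$. Over $Q'$, the scheme $g^{-1}\PP(W')$ consists of the pairs $L\subset E_0\oplus L$ with $L\subset W''$. By \eqref{delta} it has the expected codimension $\delta_0$. Hence $w_0$ restricts to $[\PP(W'')]$. By the first step, these two restrictions generate $N(Q')$. Lemmas~\ref{count} and~\ref{LH} now show that $c_1(p_\ell)$ and $w_0$ generate $N(Y_\ell)$ over $N(Y_{\ell-1})$.

The polynomial $z$ of $Y_{\ell-1}$ is the remainder of the polynomial $z$ of $Y_\ell$ modulo $p_{\ell-1}$. By induction, $N(Y_\ell)$ is generated by the $z_j$ as an algebra over $O(1,\dots,\ell;b)$. By the second step, it is spanned by the $z_S$ as a module. Its dimension is $2^\ell\dim O(1,\dots,\ell;b)$ by Lemma~\ref{count}, so the $z_S$ form a basis.

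For a general $X(k_1,\dots,k_r)$, pulling back to $Y_\ell$ shows that the $z_S$ are linearly independent over $O$. Lemma~\ref{count} shows again that they span.
\end{proof}

\begin{rem}\label{special}
Two special cases complete the description.

(a) At the split symplectic level, $N(X(k_1,\dots,k_r))$ is the Chow ring mod $2$ of a split symplectic flag variety. By Borel's presentation \cite{Borel}, it is the universal ring carrying monic polynomials $p_1\mid\dots\mid p_r$ such that the coefficients of the remainder of $x^{n/2}$ modulo $p_r$ have square zero.

(b) If $\sigma$ is orthogonal and $k_r=a=n/2$, then $X(k_1,\dots,k_r)_K$ has two components. If $m\geq2$, then $N^0=\FF$, so the whole ring is carried by the component lying over $W$. If $m=1$, the idempotent $z_{a-1}$ is $0$ on that component and $1$ on the other.
\end{rem}

With the K\"unneth formula, we now know $N_\lambda(Y)$ for every admissible $Y$ and every level $\lambda$.

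\section{Higher $J$-invariants and motivic decompositions}\label{main.sec}

It remains to find $H$ and $\rho$. Let $\tau\in N(X)$ be the pull-back of $h\in N(S_m)$. Let
\[\xi(x)=\xi_0+\xi_1x+\dots+\xi_{b-1}x^{b-1}\in N(X)[x]\]
be the pull-back of the polynomial $z$ of $X_a$. We put $\xi=0$ if $a=0$ or if the level is split symplectic. The same letters denote the images in $H$. By \S\ref{ring.sec}, the ring $H$ is spanned by the monomials $\tau^i\xi_S$. Since $\PP(W)$ and $\PP(W')$ are disjoint, the $\xi_j$ vanish at $e$.

\begin{prop}\label{action}
On the numerical rings of the varieties $S(k_1,\dots,k_r)$ and $X(k_1,\dots,k_r)$, with $\rho$ applied to the coefficients of polynomials, we have
\begin{equation}\label{act1}
\rho(p_i)(x+\tau)=p_i(x).
\end{equation}
On $N(X(k_1,\dots,k_r))$, if the level is not split symplectic, we also have
\begin{equation}\label{act2}
\rho(z)(x+\tau)=z(x)+\bigl(\xi(x)\bmod p_r(x)\bigr).
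\end{equation}
\end{prop}

\begin{proof}
Let $Z$ be $X_m$ or $S_m$. On $S_m\times Z$, let $L_1$ and $L_2$ be the two tautological bundles. The top Chern class of $\Hom_D(L_2,L_1)$ is rational of degree $m^2$. Over $K$ it restricts to $h$ on each factor, since dual bundles have the same Chern classes mod $2$. As $N(S_m)$ vanishes in degrees strictly between $0$ and $m^2$, this class equals $h\otimes1+1\otimes h$. Therefore $\rho(h)=h+\tau$. Applying $\rho$ to the relation $p(h)=0$ in \eqref{pb}, we find that the monic polynomial $\rho(p)(x+\tau)$ vanishes at $h$. So it equals $p(x)$, which is \eqref{act1}.

We now prove \eqref{act2}, and may assume $a>0$. On $X_a$ we have $p=x^b$, so \eqref{act1} gives
\begin{equation}\label{tau}
(x+\tau)^b=x^b\quad\text{in }H[x].
\end{equation}
The class $\gamma$ of the incidence variety $\PP(\mathcal E)\subset X_a\times Q$, pulled back to $X\times Q$, is a rational lift of $\varepsilon$. Expand it in the basis $h^j$, $\varepsilon h^j$ of $N(Q)$. For $j>0$ the coefficient of $\varepsilon h^j$ has negative degree, so it vanishes. The coefficient of $\varepsilon$ is $\pr_{X*}(\gamma h^{b-1})=1$. Since $\varepsilon\varepsilon'=0$, the coefficient of $h^j$ is
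\[\pr_{X*}(\gamma\,\varepsilon'h^{b-1-j})=w_{b-1-j}=\xi_j.\]
Thus $\rho(\varepsilon)=\varepsilon+\xi(h)$.

The same formula holds for $\varepsilon'$. Indeed, $\varepsilon+\varepsilon'$ is a polynomial in $h$, homogeneous of degree $\delta_0$. By \eqref{delta} it vanishes unless $m=1$ and $n=2a$. In that case the Lagrangians $W$ and $W'$ lie in the same family if $a$ is even, so again $\varepsilon=\varepsilon'$. If $a$ is odd, then $\tau=0$ in $H$ by \eqref{tau}, and $\rho$ fixes $h$.

Finally, apply $\rho$ to $g^*\varepsilon'=z(h)$. We get $\rho(z)(h+\tau)=z(h)+\xi(h)$ in $H\otimes N(\PP(\mathcal E))$, which is \eqref{act2} by \eqref{pb}.
\end{proof}

\begin{prop}\label{hopf}
There are an integer $s\geq0$ and disjoint subsets $I,I'$ of $\{0,\dots,b-1\}$ with the following properties.
\begin{enumerate}
\item The monomials $\tau^i\xi_S$ with $i<2^s$ and $S\subset I$ form a basis of $H$.
\item In $H$ we have $\tau^{2^s}=0$. Moreover $\xi_j=\tau^{\delta_j}\neq0$ for $j\in I'$, and $\xi_j=0$ for $j\notin I\cup I'$. The set $I'$ is empty if $m\geq2$ or $s=0$.
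\item We have $\xi_j^2=0$ if $m\geq2$, and $\xi_j^2=\xi_{j-\delta_j}$ if $m=1$.
\item The form $\int$ is the coefficient of $\tau^{2^s-1}\xi_I$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition~\ref{action} to $S_m$ and $X_a$, and use the last assertion of Proposition~\ref{group}. We get $\tau(g^{-1}g')=\tau(g)+\tau(g')$. So $\tau$ is a homomorphism $\HH\to\mathbb G_a$, and the nilpotent primitive element $\tau$ generates a Hopf subalgebra $\FF[\tau]/(\tau^{2^s})$ of $H$. Let $\HH_0=\Spec(H/\tau H)$ be the kernel. By the theory of quotients of affine group schemes \cite[Ch.~14--16]{Wat}, this subalgebra consists of all functions invariant under $\HH_0$, and $\dim H=2^s\dim(H/\tau H)$. We also get
\begin{equation}\label{add}
\xi_j(g^{-1}g')=\xi_j(g)+\xi_j(g')\qquad\text{for }g\in\HH_0,\ g'\in\HH.
\end{equation}

Let $I$ be the set of those $j$ for which $\xi_j\neq0$ in $H/\tau H$. These elements are primitive in $H/\tau H$ by \eqref{add}. They are linearly independent since their degrees are distinct. Their square-free monomials are then linearly independent as well: the reduced coproduct with $r$ factors kills the monomials of length less than $r$, and sends a monomial of length $r$ to the sum of the tensor products of its factors in all orders. Hence $\dim H=2^{s+|I|}$.

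For $j\notin I$, the function $\xi_j$ is invariant under $\HH_0$ by \eqref{add}, so it lies in $\FF[\tau]$. It is homogeneous and vanishes at $e$, so it is $0$ or a positive power of $\tau$. If $m\geq2$ it is $0$, because $m^2$ does not divide $\delta_j$. This proves (2). The monomials in (1) therefore span $H$, and they form a basis by the dimension count. Assertion (3) is part of Proposition~\ref{ring}.

The form $\int$ is homogeneous, and it is non-zero on every non-zero ideal of $H$. Suppose first that $\delta_j>0$ for all $j\in I$. Then $\tau^{2^s-1}\xi_I$ is the only basis element of top degree and spans an ideal, so (4) follows. Otherwise $m=1$, $n=2a$, and $I$ contains $a-1$. The top degree part then has a basis $u$, $\xi_{a-1}u$, where $\xi_{a-1}u=\tau^{2^s-1}\xi_I$ and $\xi_{a-1}$ is idempotent. Each of $\xi_{a-1}u$ and $(1+\xi_{a-1})u$ spans an ideal. So $\int\xi_{a-1}u=1$ and $\int u=0$.
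\end{proof}

\begin{defi}
The triple $J_\lambda=(s,I,I')$ is the \emph{higher $J$-invariant} of $(A,\sigma)$ at the level $\lambda$.
\end{defi}

The rings $N_\lambda(Y)$ and the formulas \eqref{act1} and \eqref{act2} involve only the type of $\sigma$, the type of $Y$ and the integers $n$, $\deg D$, $a$, $m$, together with the choice of a component in the situation of Remark~\ref{special}(b). All further dependence on the field and the involution is contained in $J_\lambda$. We can now state the main result.

\begin{thm}\label{main}
Let $(A,\sigma)$ be a central simple algebra of degree at least $3$ with an orthogonal or symplectic involution, over a field of characteristic different from $2$. Let $Y$ be an admissible variety, for instance a product of projective homogeneous varieties under the group of $(A,\sigma)$. The complete decomposition of its motive with coefficients in $\FF$ is
\[M(Y)\simeq\bigoplus_{\lambda}\bigoplus_{i\geq0}U_\lambda\{i\}^{\oplus\mu(\lambda,i)},\]
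where $\lambda$ runs through the levels and the multiplicities are obtained as follows.

Let $J_\lambda=(s,I,I')$, let $H$ be the algebra of Proposition~\ref{hopf}, and let $N_\lambda(Y)$ be the ring described in \S\ref{ring.sec}. For $u\in N_\lambda(Y)$, compute $\rho(u)\in H\otimes N_\lambda(Y)$ by applying \eqref{act1} and \eqref{act2} in each factor of $Y$, and let $\omega_\lambda(u)$ be the coefficient of $\tau^{2^s-1}\xi_I$ in the result. Then $\mu(\lambda,i)$ is the dimension of the degree $i$ part of the image of $\omega_\lambda$.
\end{thm}

\begin{proof}
By Proposition~\ref{summands}, the decomposition has this shape. By Lemma~\ref{norm} and Proposition~\ref{omega}, the multiplicities are the graded dimensions of the image of $(\int\otimes1)\circ\rho$. Propositions~\ref{action} and~\ref{hopf} identify this operator with the one in the statement.
\end{proof}

Write $\mu_\lambda(Y)=\sum_i\mu(\lambda,i)t^i$. For a motive $M$, let $T_\lambda(M)$ be the Poincar\'e polynomial of the Tate trace of $M$ over $K_\lambda$. Thus $T_\lambda(M(Y))$ is the Hilbert polynomial of $N_\lambda(Y)$.

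\begin{cor}\label{traces}
The higher $J$-invariants determine the higher Tate traces, and in particular the Poincar\'e polynomials, of all the upper motives. If $X_\lambda$ denotes the variety of the level $\lambda$, then for every level $\kappa$,
\[T_\kappa(U_\lambda)=\frac1{\mu_\lambda(X_\lambda)}\Bigl(T_\kappa(M(X_\lambda))-\sum_{\lambda'\neq\lambda}\mu_{\lambda'}(X_\lambda)\,T_\kappa(U_{\lambda'})\Bigr),\]
and this recursion terminates.
\end{cor}

\begin{proof}
The formula is Theorem~\ref{main} for $Y=X_\lambda$, and $\mu_\lambda(X_\lambda)\neq0$. Write $\lambda'\geq\lambda$ if $X_\lambda$ is isotropic over $K_{\lambda'}$. This is a partial order on the finite set of levels, and only levels $\lambda'>\lambda$ contribute to the sum. So the recursion terminates.

Tate traces do not change on passing to a $2$-special closure, as numerical triviality is preserved and detected by transfers of odd degree (see also \cite[\S5]{dCQ}). By the proof of Proposition~\ref{summands}, the Tate trace over a $2$-special field of level $\kappa$ is the one over $K_\kappa$. Hence the $T_\kappa(U_\lambda)$ give the Tate traces over all extensions of $F$.
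\end{proof}

\begin{ex}
Let $m\geq2$ and $a>0$, and take $Y=X_m$. Then $N_\lambda(Y)=\FF[h,z_0]/(h^b,z_0^2)$, with $\rho(h)=h+\tau$ and $\rho(z_0)=z_0+\xi(h)$. By \eqref{tau}, $2^s$ divides $b$. We obtain
\[\mu_\lambda(X_m)=\begin{cases}
(1+t^{\delta_0})\sum_{0\leq i<b,\ 2^s\mid i}t^{im^2}&\text{if }I=\emptyset,\\[2pt]
\sum_{j\leq i<b,\ 2^s\mid i-j}t^{im^2}&\text{if }I=\{j\},\\[2pt]
0&\text{if }|I|\geq2.\end{cases}\]
\end{ex}

\section{Application to quadratic forms}

Let $\sigma$ be adjoint to a quadratic form $q$ of dimension $n$, with quadric $Q=X_1$. Then $D=F$, so $m=1$, $\tau=0$ and $s=0$. By Springer's theorem, the levels are the elements $a$ of the splitting pattern $\mathcal P$. The invariant at the level $a$ is a single set $I_a\subset\{0,\dots,a-1\}$. Formula \eqref{act2} reads $\rho(z_i)=z_i+y_i$, and $\rho$ is $O$-linear. Theorem~\ref{intro} therefore follows from Theorem~\ref{main} and the first assertion of the next proposition.

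\begin{prop}\label{graph}
Let $a\in\mathcal P$. Let $a^-$ be the preceding element of $\mathcal P$, or $-1$ if there is none.
\begin{enumerate}
\item We have $I_a\subset\mathcal P$. If $a^-\geq0$, then $a^-\in I_a$.
\item For $a^-<k\leq a$ we have
\[\mu_a(X_k)=\binom ak_{\!t}\prod_{j<k,\ j\notin I_a}(1+t^{\delta_j}),\]
where the first factor is a Gaussian binomial coefficient.
\item We have $T_a(U_a)=\prod_{j\in I_a}(1+t^{\delta_j})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $0\leq i<a$ with $i\notin\mathcal P$. The Witt index of $q$ over $F(X_i)$ exceeds $i$. So there is a rational class $\gamma$ on $X_i\times Q$ whose generic fiber is a linear subspace of dimension $i$. Let $\gamma_0\in N(Q)$ be its image under the augmentation $N(X_i)\to\FF$. It has dimension $i$ and $\deg(\gamma_0h^i)=1$, so $\gamma_0\in\varepsilon h^{a-1-i}+\FF[h]$.

The augmentation sends $p$ to $x^i$. By \eqref{act2}, it is preserved by every point $g$ of $\HH$ with $\xi_0(g)=\dots=\xi_{i-1}(g)=0$. Such a point fixes the rational class $\gamma$, hence also $\gamma_0$. But it sends $\gamma_0$ to $\gamma_0+\xi_i(g)h^{a-1}$. Thus $\xi_i$ lies in the ideal $(\xi_0,\dots,\xi_{i-1})$ of $H$. Since squaring does not increase indices, this ideal is spanned by the basis monomials which involve an index less than $i$. Therefore $i\notin I_a$, and $I_a\subset\mathcal P$.

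Suppose that $k\leq a$ and $I_a\subset[0,k)$. Then $y_j=\xi_j$ for all $j<k$. So $\omega(z_S)=z_{S\setminus I_a}$ if $S\supset I_a$, and $\omega(z_S)=0$ otherwise. This gives (2). It also shows that $U_a\{0\}$ is a summand of $M(X_k)$, so that $X_a$ is isotropic over the function field of a component of $X_k$. This is false for $k=a^-\geq0$, so $a^-\in I_a$.

Finally, the summands of $M(X_a)$ other than shifts of $U_a$ have no Tate summand over $K_a$. Dividing $T_a(M(X_a))=\prod_{j<a}(1+t^{\delta_j})$ by $\mu_a(X_a)$ gives (3).
\end{proof}

The multiplicities in (2) are the ones recorded by the intermediate $J$-invariants of \cite{LSZ}. For the largest $a\in\mathcal P$ and a group of inner type, the degrees $\delta_j$ with $j\in I_a$ are those of the non-rational classes $e_i$, so we recover Vishik's $J$-invariant. By (1), the whole system is a graph with vertex set $\mathcal P$, in which $j<a$ are joined when $j\in I_a$. Consecutive vertices are always joined.

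\begin{cor}\label{complete}
Let $q$ and $q'$ be quadratic forms of the same dimension and with the same splitting pattern, over possibly different fields. The following are equivalent:
\begin{enumerate}
\item[(i)] $I_a(q)=I_a(q')$ for all $a\in\mathcal P$;
\item[(ii)] the multiplicities $\mu_a(X_k)$ are the same for $q$ and $q'$, for all $a$ and $k$;
\item[(iii)] the polynomials $T_{a'}(U_a)$ are the same for $q$ and $q'$, for all $a,a'\in\mathcal P$.
\end{enumerate}
If they hold, the multiplicities agree for all products of flag varieties of $q$ and $q'$.
\end{cor}

\begin{proof}
By Theorem~\ref{main} and Corollary~\ref{traces}, (i) implies all the other assertions. A product $\prod(1+t^\delta)$ over a set of non-negative integers determines that set. So (ii) and (iii) each imply (i), by Proposition~\ref{graph}.
\end{proof}

\begin{cor}\label{occurs}
Let $a\in\mathcal P$ with $a\geq1$, and let $k\geq1$.
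\begin{enumerate}
\item A shift of $U_a$ is a summand of $M(X_k)$ if and only if $|I_a|\leq k\leq a$.
\item A shift of $U_a$ is a summand of $M(Q^k)$ if and only if $|I_a|\leq k$.
\item For $k<n/2$, the motive $M(X_k)$ is indecomposable if and only if $k\in\mathcal P$, $|I_k|=k$, and $|I_{a'}|>k$ for all $a'\in\mathcal P$ with $a'>k$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $r=|I_a|$. A product of generators $\xi_j$ is zero or a square-free monomial, and it gets shorter whenever a factor is repeated. So $\int$ kills every product of fewer than $r$ linear combinations of the $\xi_j$. It sends a product of $r$ such combinations to the determinant of their coefficients. In particular $\omega=0$ on $N(X_k)$ and on $N(Q^k)$ if $k<r$. We also have $N(X_k)=0$ if $k>a$.

Suppose that $r\leq k\leq a$. Choose a set $I^*$ of $k$ elements with $I_a\subset I^*\subset[0,a)$. Consider the $k\times k$ matrix whose rows are the coefficients of $x^j\bmod p$, for $j\in I^*$. Evaluating at the roots of $p$ shows that its determinant is a quotient of two alternants. It is the Schur polynomial of a partition contained in the $k\times(a-k)$ rectangle, hence a non-zero Schubert class in $O$. By Laplace expansion, some $r\times r$ minor in the rows $I_a$ is non-zero. If $T$ is its set of columns, then $\omega(z_T)=\int y_T\neq0$. This proves (1).

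On $Q^k$ with $k\geq r$, we have $\omega(\varepsilon_1\cdots\varepsilon_r)=\det(h_i^j)_{i\leq r,\,j\in I_a}$. This is non-zero in $\FF[h_1,\dots,h_r]/(h_1^a,\dots,h_r^a)$, which proves (2).

For (3), let $a$ be the least element of $\mathcal P$ with $a\geq k$. By Proposition~\ref{graph}(2), the upper motive $U_a$ occurs exactly once in $M(X_k)$ if and only if $a=k$ and $|I_k|=k$. By (1), no other upper motive occurs if and only if $|I_{a'}|>k$ for all $a'>a$.
\end{proof}

\begin{ex}
Let $q$ be an anisotropic $12$-dimensional form with trivial discriminant and Clifford invariant. Then $\mathcal P=\{0,2,6\}$ and $I_2=\{0\}$. The non-rational special classes are $e_3$ and $e_5$ (see for instance \cite{LSZ}), so $I_6=\{0,2\}$. Proposition~\ref{graph} and Corollary~\ref{occurs} give $M(Q)=U_2\oplus U_2\{1\}$ and $\mu_2(X_2)=1+t^8$.

For $k=2$ and $a=6$ we have $y_0=\xi_0+c_2\xi_2$ and $y_1=c_1\xi_2$. So the image of $\omega$ is the ideal $c_1O$ of $O=\Ch(\Gr(2,6))$. Since $O/c_1O=\FF[c_2]/(c_2^3)$, we get
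\[\mu_6(X_2)=t+t^2+2t^3+2t^4+2t^5+2t^6+t^7+t^8.\]
The motive of $X_2$, which has rank $60$, thus consists of two summands of rank $6$ and twelve summands of rank $4$.
\end{ex}

\end{document}
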